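\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\td}{\tilde d}
\newcommand{\tm}{\tilde\mu}
\newcommand{\tB}{\tilde B}

\begin{document}

\title[Critical integral bounds on the Ricci curvature]
{Volume growth and Poincar\'e inequalities under critical integral bounds on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete Riemannian manifolds of dimension $n\geq3$ on which the negative part of the Ricci curvature is controlled only in the scale invariant norm $L^{n/2}$. If this norm is small and the manifold is non-collapsed at all scales, we prove volume comparison, the Poincar\'e inequality and a Myers theorem. These endpoint results for the theory of Petersen and Wei follow from a theorem under a Fefferman--Phong condition of exponent $q>(n-1)/2$, in which collapsing is allowed. The number $(n-1)/2$ is sharp.

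We also prove that a Sobolev inequality and an $L^{n/2}$ bound of \emph{arbitrary size} on the negative part of the Ricci curvature imply the estimate $\operatorname{vol}B(x,r)\leq Cr^n$. This removes the elliptic equation, and the bound on the full curvature tensor, from the volume growth theorem of Tian and Viaclovsky. The proofs use positive solutions of Schr\"odinger equations for which no uniform Harnack inequality is available.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, complete, connected Riemannian manifold of dimension $n\geq 3$, with distance $d$ and volume measure $\mu$. We are interested in the consequences of the curvature bound
\begin{equation}\label{ric}
\Ric\geq(\kappa-\sigma)\,g .
\end{equation}
Here $\kappa$ is a constant, and $\sigma\geq0$ is a continuous function which is controlled only through the scale invariant integral $\int\sigma^{n/2}d\mu$.

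When $\sigma$ is small in $L^q$ for some $q>n/2$, there is a well developed comparison theory. It goes back to Gallot \cite{Gal88}, Yang \cite{Yan92}, and Petersen and Wei \cite{PW97,PW01}; see also \cite{Aub07,DWZ18,Ket21}. Its constants degenerate as $q\to n/2$. Much of the theory has been extended to $\sigma$ in the Kato class by Carron \cite{Car19} and by Carron, Mondello and Tewodrose \cite{CMT}, and recently to non-smooth spaces in \cite{BRRT}. The Kato class does not contain $L^{n/2}$, as the singularity $|x|^{-2}/\log(1/|x|)$ shows. At the exponent $n/2$ itself, the uniform volume estimates known to us use more information: control of the full curvature tensor \cite{Yan92,CHL24}, a fixed conformal class \cite{ACT21}, or an elliptic system for the curvature \cite{TV05,TV08}.

In this paper \emph{we treat the exponent $n/2$ with no curvature hypothesis other than} (\ref{ric}). The results are obtained by comparing $M$ with weighted manifolds of the following kind.

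\begin{defn}\label{tc}
The \emph{time change} of $M$ by a smooth function $f\geq0$ is the complete weighted manifold with metric $\tg=e^{2f}g$ and measure $\tm=e^{2f}\mu$. Thus $\tm=e^{-\psi}\operatorname{vol}_{\tg}$ with $\psi=(n-2)f$. For $N>n$, its Bakry--\'Emery tensor is
$$\Ric_N=\Ric_{\tg}+\nabla^2_{\tg}\psi-\frac{d\psi\otimes d\psi}{N-n}.$$
\end{defn}

We write $\td$ for the distance of $\tg$, and $V_\kappa(r)$ for the volume of a ball of radius $r$ in the simply connected $n$-dimensional space form with Ricci curvature $\kappa$. Our first result is the following.

\begin{thm}\label{small}
There are positive constants $\eps_0$ and $C$, depending only on $n$, with the following property. Suppose that (\ref{ric}) holds with $|\kappa|\leq1$, and that for some $v>0$ and $0<\eps\leq\eps_0$,
\begin{equation}\label{crit}
\mu(B(x,r))\geq vr^n,\qquad \int_{B(x,1)}\sigma^{n/2}d\mu\leq v\,\eps^{n/2},
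\end{equation}
for all $x\in M$ and $0<r\leq1$. Then:

(i) For every $R\in(0,1]$, there is a time change of $M$ such that
$$\Ric_N\geq(\kappa-C\eps R^{-2})\,\tg,\qquad N=n+C\eps,$$
$$d\leq\td\leq d+C\eps(R+d),$$
and $\tm(B(x,R))\leq(1+C\eps)\mu(B(x,R))$ for all $x\in M$.

(ii) For all $x\in M$, $0<r\leq R\leq1$, and locally Lipschitz $\varphi$,
\begin{gather}
\frac{\mu(B(x,R))}{V_\kappa(R)}\leq\Bigl(\frac{2R}{r}\Bigr)^{C\eps}\frac{\mu(B(x,r))}{V_\kappa(r)},\label{relvol}\\
\mu(B(x,r))\leq(1+C\eps|\log\eps|)\,V_\kappa(r),\label{absvol}\\
\inf_{c\in\mathbf R}\int_{B(x,r)}|\varphi-c|^2d\mu\leq Cr^2\int_{B(x,2r)}|\nabla\varphi|^2d\mu.\label{poinc}
\end{gather}
\end{thm}

\begin{cor}\label{cor}
Consider the manifolds of Theorem \ref{small}, with a base point $o$ and the measure $\mu/\mu(B(o,1))$.

(a) They form a precompact family in the pointed measured Gromov--Hausdorff topology. If $\kappa$ is fixed and $\eps\to0$ along a convergent sequence, then the limit is an $\mathrm{RCD}(\kappa,n)$ space.

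(b) If $\kappa=1$, then $\operatorname{diam}M\leq(1+C\eps)\pi\sqrt{n-1}$, and $\pi_1(M)$ is finite.
\end{cor}

\begin{rem}
Some hypothesis at small scales is needed, since smallness of $\|\sigma\|_{n/2}$ alone does not yield the Myers theorem \cite{Aub07}. The factor $(2R/r)^{C\eps}$ in (\ref{relvol}) cannot be replaced by a constant, in contrast with the case $q>n/2$; see Section \ref{sharp}.
\end{rem}

The method is taken from the work of Jaye, Maz'ya and Verbitsky \cite{JMV12,JMV13} on form bounded potentials. For such a potential, a positive solution of $-\Delta u=\sigma u$ may be unbounded. They showed that its \emph{averages} are nevertheless under control: $u$ has doubling properties, and it is highly integrable if the form bound is small. They then read off the structure of $\sigma$ from the Riccati equation satisfied by $\log u$.

We apply this scheme to the curvature. If $-\Delta u=K\sigma u$ with $K$ large, then $f=K^{-1}\log u$ solves
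$$-\Delta f=K|\nabla f|^2+\sigma,$$
and the time change by $f$ removes $\sigma$ from (\ref{ric}). This last observation is due to Carron, Mondello and Tewodrose \cite{CMT}, whose paper is the closest to ours. Under their Kato condition $u$ is bounded, so that $\tg$ and $g$ are bi-Lipschitz equivalent. We have only averages of $u$, and this creates two difficulties. To compare distances we must integrate $u$ along individual geodesics. Moreover, the estimates for $u$ require the doubling property that we are trying to prove, so they have to be run within an induction on scales.

\subsection{Euclidean volume growth}
Our second result has no smallness assumption.

\begin{thm}\label{growth}
Let $0<R\leq\infty$, and suppose that
\begin{equation}\label{sob}
\|\varphi\|^2_{2n/(n-2)}\leq S\int_M\bigl(|\nabla\varphi|^2+R^{-2}\varphi^2\bigr)d\mu,\quad\text{for all }\varphi\in C_0^\infty(M).
\end{equation}
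Suppose that (\ref{ric}) holds with $\kappa=-R^{-2}$ and $\int_M\sigma^{n/2}d\mu\leq\Lambda<\infty$. Then
$$\mu(B(x,r))\leq C(n,S,\Lambda)\,r^n,\quad\text{for all }x\in M\text{ and }0<r<R.$$
\end{thm}

In particular, a complete manifold with the Euclidean Sobolev inequality and $\Ric_-\in L^{n/2}$ has Euclidean volume growth. The reverse bound $\mu(B(x,r))\geq c(n,S)r^n$ is a classical consequence of (\ref{sob}). For fixed $n$, $S$, $R$ and $\Lambda$, these manifolds are therefore uniformly Ahlfors regular up to scale $R$, and precompact in the pointed Gromov--Hausdorff topology.

Tian and Viaclovsky \cite{TV05,TV08} proved such an estimate for critical metrics in dimension four, under bounds on the Sobolev constant and on the $L^2$ norm of the curvature tensor. It is the main step in their orbifold compactness theorem, and it relies on the pointwise curvature estimates that the equation provides. Without an equation, Euclidean growth was known under additional conditions of Kato type, for instance $\Ric_-\in L^{n/2-\delta}\cap L^{n/2+\delta}$; see \cite{Car19} and the survey \cite{Car20}. Theorem \ref{growth} settles the borderline case $\delta=0$.

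\subsection{The plan of the paper}
Section \ref{general} states a more general form of Theorem \ref{small}, and Section \ref{prelim} collects the tools. The general theorem and Corollary \ref{cor} are proved in Section \ref{proof}. Section \ref{sharp} contains two examples. In Section \ref{growthsec} we prove Theorem \ref{growth}.

\section{The main result for the general curvature condition}\label{general}

The hypothesis (\ref{crit}) is used only through the inequality
\begin{equation}\label{FP}
r^2\Bigl(\fint_{B(x,r)}\sigma^q\,d\mu\Bigr)^{1/q}\leq\eps,
\end{equation}
which it implies with $q=n/2$. In $\mathbf R^n$, and for $q>1$, this is the sufficient condition of Fefferman and Phong for form boundedness \cite{Fef83}.

\begin{thm}\label{main}
Let $q>(n-1)/2$. There are positive constants $\eps_0$ and $C$, depending only on $n$ and $q$, with the following property. Suppose that (\ref{ric}) holds with $|\kappa|\leq1$, and that (\ref{FP}) holds for all $x\in M$ and $0<r\leq1$, with $0<\eps\leq\eps_0$. Then the conclusions of Theorem \ref{small} and Corollary \ref{cor} hold.
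\end{thm}

No lower bound on volumes is assumed here. If $q>n/2$, then smallness in (\ref{FP}) for $r=1$ implies smallness for all $r\leq 1$ (see \cite{PW01,DWZ18}), so the theorem includes the setting of Petersen and Wei.

\begin{rem}\label{sharprem}
The theorem is false if $q<(n-1)/2$, and also if $q=(n-1)/2$ and $n\geq4$; see Section \ref{sharp}. We do not decide the one remaining case $n=3$, $q=1$.
\end{rem}

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Balls $B(x,r)$ and $\tB(x,r)$ are open, and refer to $d$ and $\td$ respectively. Averages and $L^p$ norms are taken with respect to $\mu$. Integrals over curves are taken with respect to $g$-arclength. In Sections \ref{prelim} and \ref{proof}, the letters $c$ and $C$ denote positive constants depending only on $n$ and $q$.

We may assume that $\sigma$ is smooth. Indeed, it can be replaced by a smooth majorant at the cost of replacing $\eps$ by $2\eps$, or $\Lambda$ by $\Lambda+1$.

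Let $P_t=e^{t\Delta}$ be the minimal heat semigroup of $M$, with kernel $p_t(x,y)$, and put
$$G=\int_0^1P_t\,dt.$$
If $F\geq0$ and $F$, $GF$, $P_1F$ are locally integrable, then in the sense of distributions
\begin{equation}\label{Geq}
-\Delta GF=F-P_1F.
\end{equation}

We denote by $\sn_k$ the solution of $y''+ky=0$ with $y(0)=0$ and $y'(0)=1$, and we set $V_{\kappa,N}(r)=|S^{n-1}|\int_0^r\sn_{\kappa/(N-1)}(t)^{N-1}dt$. Thus $V_{\kappa,n}=V_\kappa$.

\subsection{The logarithmic substitution}
The following computation is known; see \cite{St18,CMT}.

\begin{lem}\label{conf}
Let $u\geq1$ be smooth and let $K>n-2$. The time change by $f=K^{-1}\log u$ satisfies
$$\Ric_N\geq\Ric-\frac{\Delta u}{Ku}\,g,\quad\text{where }N=n+\frac{(n-2)^2}{K-n+2}.$$
\end{lem}

\begin{proof}
The formulas for a conformal change are
\begin{align*}
\Ric_{\tg}&=\Ric-(n-2)(\nabla^2f-df\otimes df)-(\Delta f+(n-2)|\nabla f|^2)g,\\
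\nabla^2_{\tg}f&=\nabla^2f-2\,df\otimes df+|\nabla f|^2g.
\end{align*}
Hence $\Ric_N=\Ric-(\Delta f)g-K\,df\otimes df$. Finally, $df\otimes df\leq|\nabla f|^2g$ and $\Delta f+K|\nabla f|^2=\Delta u/(Ku)$.
\end{proof}

For every time change we have
\begin{equation}\label{mono}
\tB(x,r)\subset B(x,r),\qquad\mu\leq\tm,\qquad|d\varphi|^2_{\tg}\,\tm=|d\varphi|_g^2\,\mu.
\end{equation}

\subsection{Comparison on weighted manifolds}
We use two standard facts, the inequalities of Bishop--Gromov and of Buser; see \cite{Qia97,WW09} and \cite[Ch.~5]{SC02}. Let $n<N\leq n+1$. If $\Ric_N\geq\kappa'\tg$ on $\tB(x,R)$ and $\kappa'R^2\leq4$, then
\begin{equation}\label{BG}
\frac{\tm(\tB(x,R))}{\tm(\tB(x,r))}\leq\frac{V_{\kappa',N}(R)}{V_{\kappa',N}(r)},\qquad0<r\leq R.
\end{equation}
If $\Ric_N\geq-10r^{-2}\tg$ on $\tB(x,10r)$, then, with $A_n$ depending only on $n$,
\begin{equation}\label{buser}
\inf_c\int_{\tB(x,r)}|\varphi-c|^2d\tm\leq A_nr^2\int_{\tB(x,r)}|d\varphi|_{\tg}^2\,d\tm.
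\end{equation}

Since $N>n$, we cannot obtain an absolute volume bound by letting $r\to0$ in (\ref{BG}). The next lemma provides one. The integration by parts in its proof is familiar from \cite{WW09,MW11}. What matters for us is that $\psi$ needs an upper bound at a single point only.

\begin{lem}\label{bishop}
Consider a time change of $M$. Let $\kappa'\ell^2\leq4$, and let $Y\subset\tB(x,\ell)$ be measurable. Suppose that $\Ric_N\geq\kappa'\tg$ along every minimizing $\tg$-geodesic from $x$ to a point of $Y$. Then
$$\tm(Y)\leq e^{\psi(x)}V_{\kappa'}(\ell).$$
\end{lem}

\begin{proof}
Write $\sn=\sn_{\kappa'/(n-1)}$. Consider such a geodesic, of unit speed and length $r<\ell$, which ends outside the cut locus of $x$. Let $J(t)$ be the density of $\operatorname{vol}_{\tg}$ in polar coordinates along it. The function $H=J'/J$ satisfies
$$H'+\frac{H^2}{n-1}\leq-\Ric_{\tg}(\partial_t,\partial_t)\leq\psi''-\kappa'.$$
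Therefore $b=(\log(J/\sn^{n-1}))'$ satisfies $(\sn^2b)'\leq\sn^2\psi''$. Integrating twice, we get
$$\log\frac{J(r)}{\sn(r)^{n-1}}\leq\int_0^rw\,\psi''dt=\psi(0)+\psi(r)+\int_0^rw''\psi\,dt,$$
where $w(t)=\sn(t)\sn(r-t)/\sn(r)$. Now $\psi\geq0$, and $w''(t)=-2\sn'(r-2t)/\sn(r)\leq0$ because $\kappa'r^2/(n-1)<\pi^2/4$. Hence $e^{-\psi(r)}J(r)\leq e^{\psi(0)}\sn(r)^{n-1}$. Integration in polar coordinates proves the lemma.
\end{proof}

\subsection{Doubling and the heat kernel}\label{exps}
Given $q>(n-1)/2$, we fix numbers $p,s,\theta,\nu$ such that
$$\frac{n-1}2<p<q,\qquad\theta=\frac1s=\frac1p-\frac1q,\qquad s>\max(n,2p),$$
$$n<\nu<\min(n+1,\,2p+1).$$
This is achieved by taking $p$ close to $q$. Note that $p>1$.

\begin{defn}
A pair $(x,r)$ is \emph{regular} if $\mu(B(x,2r))\leq2^\nu\mu(B(x,r))$, and (\ref{poinc}) holds with $C=4A_n$ for all locally Lipschitz $\varphi$.
\end{defn}

By (\ref{BG}) and (\ref{buser}) with $f=0$ and $N<\nu$, all pairs $(x,r)$ with $x$ in a given compact set and $r$ small enough are regular.

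We need the local form of the heat kernel estimates of Grigor'yan and Saloff-Coste; see \cite[Sec.~4]{St96} and \cite[Ch.~5]{SC02}. Suppose that $(z,r)$ is regular whenever $r\leq\sqrt t$ and $z\in B(x,10\sqrt t)\cup B(y,10\sqrt t)$. Then
\begin{gather}
p_t(x,y)\leq\frac{C\,e^{-d(x,y)^2/5t}}{\mu(B(x,\sqrt t))^{1/2}\mu(B(y,\sqrt t))^{1/2}},\label{upper}\\
p_t(x,y)\geq\frac{c}{\mu(B(x,\sqrt t))}\quad\text{if }d(x,y)\leq2\sqrt t.\label{lower}
\end{gather}

\section{Proof of the main result}\label{proof}

\subsection{Estimates for potentials}\label{setting}
In this subsection and the next, we fix $o\in M$ and let $L=100$ or $L=\infty$. We put $\Omega=B(o,L)$, and assume that
\begin{equation}\label{hyp}
(y,r)\text{ is regular for all }y\in B(o,10L)\text{ and }0<r\leq1.
\end{equation}
In particular, $\mu(B(y,r))\leq(2r/\rho)^\nu\mu(B(y,\rho))$ for such $y$ and $\rho\leq r\leq2$. Let $\mathcal B$ be the family of balls $B=B(x,r)$ with $r\leq1$ which meet $\Omega$. Define the Morrey norms
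$$\|h\|_{\mathcal X}=\sup_{B\in\mathcal B}r^\theta\Bigl(\fint_B|h|^s\Bigr)^{1/s},\qquad
\|F\|_{\mathcal Y}=\sup_{B\in\mathcal B}r^{2+\theta}\Bigl(\fint_B|F|^p\Bigr)^{1/p}.$$

\begin{lem}\label{pot}
There is $C_0=C_0(n,q)\geq1$ such that, for every $F\geq0$ vanishing outside $\Omega$:

(a) $P_1F\leq C_0\|F\|_{\mathcal Y}$ on $\Omega$;

(b) $\|GF\|_{\mathcal X}\leq C_0\|F\|_{\mathcal Y}$;

(c) $\int_\gamma GF\leq C_0\|F\|_{\mathcal Y}$ for every minimizing geodesic $\gamma\subset\Omega$ of length at most $1$.
\end{lem}

\begin{proof}
Let $\|F\|_{\mathcal Y}=1$, let $x,y\in B(o,2L)$, and let $0<t\leq1$. Applying the doubling property along a geodesic from $x$ to $y$, we get $\mu(B(x,\sqrt t))\leq e^{C(1+d(x,y)/\sqrt t)}\mu(B(y,\sqrt t))$. So (\ref{upper}) gives
$$p_t(x,y)\leq\frac{C\,e^{-d(x,y)^2/6t}}{\mu(B(x,\sqrt t))}.$$
For $m\geq1$, the set $\Omega\cap B(x,m+1)$ is covered by $e^{Cm}$ unit balls, each of measure at most $e^{Cm}\mu(B(x,1))$. Hence
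$$\int_{M\setminus B(x,1)}p_t(x,\cdot)F\,d\mu\leq Ct^{-\nu/2}\sum_{m\geq1}e^{Cm-m^2/6t}\leq C.$$
If $4^{-j-1}<t\leq4^{-j}$, a decomposition into dyadic annuli yields
$$\int_{B(x,1)}p_t(x,\cdot)F\,d\mu\leq C\sum_{k=0}^j2^{\nu(j-k)}e^{-c4^{j-k}}\fint_{B(x,2^{-k})}F.$$
The case $t=1$ proves (a). Integrating in $t$, we obtain
\begin{equation}\label{dyadic}
GF(x)\leq C+C\sum_{k\geq0}4^{-k}\fint_{B(x,2^{-k})}F,\qquad x\in B(o,2L).
\end{equation}

For (b) we use the argument of Hedberg and Adams \cite{Hed72,Ad75}. Let $B\in\mathcal B$ have radius $r$, let $x\in B$, and put $\mathcal MF(x)=\sup_{\rho\leq r}\fint_{B(x,\rho)}F$. The $k$-th term in (\ref{dyadic}) is at most $2^{k\theta}$. If $2^{-k}\leq r$, it is also at most $4^{-k}\mathcal MF(x)$. Summing the smaller of these bounds, we find that
$$GF(x)\leq Cr^{-\theta}+C\,\mathcal MF(x)^{\theta/(2+\theta)}.$$
The maximal theorem and the doubling property give $(\fint_B(\mathcal MF)^p)^{1/p}\leq Cr^{-2-\theta}$. Since $s\theta/(2+\theta)<p$, H\"older's inequality now proves (b).

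To prove (c), let $x_0$ be an endpoint of $\gamma$, and let $\rho\leq1$. For $x\in\gamma$ we have $\mu(B(x,\rho))\geq c\rho^\nu\mu(B(x_0,2))$. Since $\gamma$ is minimizing, it meets each ball of radius $\rho$ in a set of length at most $2\rho$. By H\"older's inequality and Fubini's theorem,
$$\int_\gamma\fint_{B(\cdot,\rho)}F\leq\Bigl(\int_\gamma\fint_{B(\cdot,\rho)}F^p\Bigr)^{1/p}\leq C\Bigl(\rho^{1-\nu}\fint_{B(x_0,2)}F^p\Bigr)^{1/p}\leq C\rho^{(1-\nu)/p}.$$
We insert this in (\ref{dyadic}). The resulting series converges because $\nu-1<2p$.
\end{proof}

Part (c) is the only place where the full strength of the assumption $q>(n-1)/2$ is used.

\subsection{Construction of a positive solution}

\begin{prop}\label{constr}
In addition to (\ref{hyp}), suppose that (\ref{FP}) holds for all balls in $\mathcal B$, and that (\ref{ric}) holds with $|\kappa|\leq1/(8C_0)$. Put $K=1/(4C_0\eps)$, and suppose that $K\geq n^2$. Then there is a smooth $h\geq0$ with $\|h\|_{\mathcal X}\leq1$, such that the time change by $f=K^{-1}\log(1+h)$ satisfies
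\begin{equation}\label{concl}
\Ric_N\geq\Bigl(\kappa-\frac1K\Bigr)\tg,\qquad\td\leq d+\frac{1+d}K,\qquad\tm\leq\Bigl(1+\frac{2h}K\Bigr)\mu
\end{equation}
on $B(o,L/2)$. Here $N\leq n+1$ is as in Lemma \ref{conf}.
\end{prop}

\begin{proof}
Take a smooth $\chi$ supported in $\Omega$, with $0\leq\chi\leq1$ and $\chi=1$ on $B(o,L/2)$. If $L=\infty$, this means that $\chi\equiv1$. For $h\geq0$, put
$$\mathcal F(h)=\chi\,(K\sigma+2\kappa_+h)(1+h),\qquad\kappa_+=\max(\kappa,0).$$
If $\|h\|_{\mathcal X}\leq1$, then $\|1+h\|_{\mathcal X}\leq2$. Since $1/p=1/q+1/s$ and $s>2p$, H\"older's inequality gives
$$\|\mathcal F(h)\|_{\mathcal Y}\leq2K\eps+4\kappa_+\leq1/C_0.$$
By Lemma \ref{pot}(b), the increasing sequence defined by $h_0=0$ and $h_{j+1}=G\mathcal F(h_j)$ stays in the unit ball of $\mathcal X$. By monotone convergence, its limit $h$ satisfies $h=GF$, where $F=\mathcal F(h)$, along with $\|h\|_{\mathcal X}\leq1$ and $\|F\|_{\mathcal Y}\leq1/C_0$.

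If $L<\infty$, then $F\in L^1(M)$. If $L=\infty$, the bounds of Lemma \ref{pot} hold on all of $M$. In both cases (\ref{Geq}) applies, and $P_1F$ is smooth. Since $F\in L^{s/2}_{\rm loc}$ and $s/2>n/2$, elliptic regularity shows that $h$ is locally bounded, and then that it is smooth.

Put $u=1+h$. By concavity, $u^{1/K}\leq1+h/K$ and $u^{2/K}\leq1+2h/K$. The latter is the third inequality in (\ref{concl}). By Lemma \ref{pot}(a) we have $P_1F\leq1$ on $\Omega$. Hence on $B(o,L/2)$,
$$-\frac{\Delta u}{Ku}=\sigma+\frac{2\kappa_+h}K-\frac{P_1F}{Ku}\geq\sigma+\kappa_+(u^{2/K}-1)-\frac1K.$$
Lemma \ref{conf} and (\ref{ric}) now give
$$\Ric_N\geq\kappa g+\kappa_+(\tg-g)-K^{-1}g\geq(\kappa-K^{-1})\tg.$$

Finally, a minimizing geodesic $\gamma$ between $x,y\in B(o,L/2)$ lies in $\Omega$. We cut it into at most $1+d(x,y)$ arcs of length at most $1$, and apply Lemma \ref{pot}(c) to each of them. This gives
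$$\td(x,y)\leq\int_\gamma(1+h/K)\leq d(x,y)+\frac{1+d(x,y)}K.\qedhere$$
\end{proof}

\subsection{The doubling property}
We now remove the assumption (\ref{hyp}). The statement is local, and we shall need it in this form in Section \ref{growthsec}.

\begin{prop}\label{reg}
There are constants $\eps_1,c_1\in(0,1)$, depending only on $n$ and $q$, with $c_1\leq1/(8C_0)$ and with the following property. Suppose that (\ref{ric}) holds with $|\kappa|r^2\leq c_1$. Suppose that (\ref{FP}) holds with $\eps=\eps_1$ for all balls of radius at most $r$ centered in $B(x,2000r)$. Then $(x,r)$ is regular.
\end{prop}

\begin{proof}
Suppose that $(x_0,r_0)=(x,r)$ is not regular. Given $(x_j,r_j)$, choose if possible a pair $(x_{j+1},r_{j+1})$ which is not regular, with $r_{j+1}\leq r_j/2$ and $d(x_j,x_{j+1})<500r_j$. The points $x_j$ stay in the relatively compact set $B(x,1000r)$, where all pairs of small radius are regular. So the process stops at some pair $(o,r_*)$.

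Rescale the metric so that $r_*=2$. Regularity and (\ref{FP}) are invariant under scaling. Now $(o,2)$ is not regular, (\ref{hyp}) holds with $L=100$, (\ref{FP}) holds on $\mathcal B$, and $|\kappa|\leq c_1$. For small $\eps_1$, we may apply Proposition \ref{constr} with $K=1/(4C_0\eps_1)$. By doubling, $\fint_{B(o,2)}h\leq C$. From (\ref{mono}) and (\ref{concl}) we obtain
$$\mu(B(o,4))\leq\tm(\tB(o,4+5/K)),\qquad\tm(\tB(o,2))\leq(1+C/K)\,\mu(B(o,2)).$$
Hence (\ref{BG}) gives
$$\frac{\mu(B(o,4))}{\mu(B(o,2))}\leq\Bigl(1+\frac CK\Bigr)\frac{V_{\kappa-1/K,N}(4+5/K)}{V_{\kappa-1/K,N}(2)}.$$
The right hand side tends to $2^n$ as $\eps_1,c_1\to0$. It is therefore less than $2^\nu$ for a choice of $\eps_1$ and $c_1$ which depends only on $n$ and $q$.

We also have $B(o,2)\subset\tB(o,4)\subset B(o,4)$, and the curvature bound in (\ref{concl}) holds on $\tB(o,40)$. By (\ref{mono}) and (\ref{buser}),
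$$\inf_c\int_{B(o,2)}|\varphi-c|^2d\mu\leq\inf_c\int_{\tB(o,4)}|\varphi-c|^2d\tm\leq16A_n\int_{B(o,4)}|\nabla\varphi|^2d\mu.$$
Thus $(o,2)$ is regular, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We take $\eps_0\leq\eps_1$, and decrease it when necessary. By Proposition \ref{reg}, every pair $(x,r)$ with $r\leq\sqrt{c_1}$ is regular.

Given $R\leq1$, put $\rho=\sqrt{c_1}R$, and apply Proposition \ref{constr} with $L=\infty$ to the metric $\rho^{-2}g$. We have $1/K=4C_0\eps$ and $N-n\leq C\eps$, and $\Ric_N$ increases with $N$. Scaling back, we obtain the bounds for $\Ric_N$ and $\td$ in part (i) of Theorem \ref{small}, as well as
\begin{equation}\label{hav}
\fint_{B(x,t\rho)}h\leq t^{-\theta},\qquad x\in M,\quad0<t\leq1.
\end{equation}
Covering $B(x,R)$ by $C$ balls of radius $\rho$, we get $\fint_{B(x,R)}h\leq C$. The bound for $\tm$ follows from (\ref{concl}), and (i) is proved.

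For (ii), use the time change given by (i) at scale $r$, and put $\kappa'=\kappa-C\eps r^{-2}$. If $r\leq R\leq\min(2r,1)$, then (\ref{BG}) gives
\begin{align*}
\mu(B(x,R))&\leq\tm\bigl(\tB(x,(1+C\eps)R)\bigr)\leq\frac{V_{\kappa',N}((1+C\eps)R)}{V_{\kappa',N}(r)}\,\tm(B(x,r))\\
&\leq(1+C\eps)\frac{V_\kappa(R)}{V_\kappa(r)}\,\mu(B(x,r)).
\end{align*}
For general $r\leq R$, at most $\log_2(2R/r)$ such steps prove (\ref{relvol}). The inequality (\ref{poinc}) follows from (\ref{mono}) and (\ref{buser}), since $B(x,r)\subset\tB(x,2r)\subset B(x,2r)$.

By (\ref{hav}) with $t=\eps$, there is a point $x'\in B(x,\eps r)$ with $h(x')\leq\eps^{-\theta}$. At this point $\psi(x')\leq C\eps|\log\eps|$. Since $B(x,r)\subset\tB(x',(1+C\eps)r)$, Lemma \ref{bishop} yields (\ref{absvol}).

It remains to prove the assertions of Corollary \ref{cor}. Precompactness follows from (\ref{relvol}) and Gromov's theorem. Now use (i) with $R=1$. On each ball of fixed radius about $o$, the distances $d$ and $\td$ differ by $O(\eps)$, and the normalized measures differ by $O(\eps)$ in total variation. So if $\eps\to0$, the manifolds and their time changes have the same limit. The time changes are $\mathrm{RCD}(\kappa-C\eps,n+C\eps)$ spaces, and (a) follows from the stability of this condition under pointed measured Gromov--Hausdorff convergence \cite{EKS15,GMS15}.

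Finally, a complete weighted manifold with $\Ric_N\geq\kappa'\tg$ and $\kappa'>0$ has diameter at most $\pi\sqrt{(N-1)/\kappa'}$ \cite{Qia97}. We apply this to the time change and to its universal cover. Since $d\leq\td$, we obtain (b). \qed

\section{A remark on sharpness}\label{sharp}

In both examples below, $\kappa=0$, the number $a\in(0,1)$ is fixed, and $T\to\infty$. The metrics are bi-Lipschitz to the Euclidean metric with constant $1/a$.

The first example justifies Remark \ref{sharprem}. It shortens a line, as in the constructions of Lee, Naber and Neumayer \cite{LNN23}. Let $\zeta:\mathbf R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. On $\mathbf R^{n-1}\times\mathbf R$, consider
$$g=|dy|^2+w(y)^2dz^2,\qquad w(y)=1-(1-a)\,\zeta\Bigl(\frac1T\log\frac1{8|y|}\Bigr).$$
Since $|\Ric|\leq C|\nabla^2w|/w$, we may take $\sigma\leq C(a)T^{-1}|y|^{-2}$, supported where $e^{-T}\leq8|y|\leq1$. For every ball $B$ of radius $r$, it follows that
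$$r^{2q}\fint_B\sigma^q\leq C(a,n,q)\begin{cases}T^{-q},&0<q<(n-1)/2,\\ T^{1-q},&q=(n-1)/2.\end{cases}$$
In the cases listed in Remark \ref{sharprem}, this tends to $0$. On the other hand, fix $y_0$ with $|y_0|=1/4$. The balls of radius $1/8$ centered at $(y_0,j)$, for integers $0\leq j\leq1/(2a)$, are disjoint and Euclidean. Travelling first along the axis, we see that they all lie in $B(0,1)$. Since $a$ is arbitrary, uniform doubling, the upper volume bound and precompactness all fail.

The second example concerns (\ref{relvol}). On $\mathbf R^n$, let $g=dr^2+\phi(r)^2g_{S^{n-1}}$ with $\phi(0)=0$. Let $\phi'$ be smooth, equal to $1$ near $0$, decrease to $a$ on $[0,1]$, and equal $a$ on $[1,T]$. Let it then increase to $1$ on $[T,Te^T]$ with $r\phi''\leq2/T$, and equal $1$ afterwards. We may take $\sigma=(n-1)(\phi'')_+/\phi$, so that
$$\int\sigma^{n/2}d\mu\leq C(a,n)\,T^{1-n/2}.$$
Thus (\ref{crit}) holds with $v=v(a,n)$ and arbitrarily small $\eps$, for every constant multiple of $g$. But $\mu(B(0,r))/V_0(r)$ is close to $a^{n-1}$ at $r=T$, and tends to $1$ as $r\to\infty$. So the factor in (\ref{relvol}) cannot be replaced by a dimensional constant.

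\section{The proof of Theorem \ref{growth}}\label{growthsec}

Here $q=n/2$, and $p,s,\nu$ are as in Section \ref{exps}. Constants may depend on $n$ and $S$. We may assume that $R<\infty$, since the hypotheses persist when $R$ is decreased.

We recall three classical consequences of (\ref{sob}) with $R\geq1$:
\begin{gather}
\mu(B(x,r))\geq vr^n\quad(0<r\leq1),\qquad v=v(n,S)>0,\label{nc}\\
p_t(x,y)\leq Ct^{-n/2}e^{-d(x,y)^2/5t}\quad(0<t\leq1),\label{gauss}\\
\|GF\|_s\leq C\|F\|_p,\qquad 1/s=1/p-2/n.\label{hls}
\end{gather}
See \cite{SC02}, \cite{Dav89} and \cite{Var85} respectively. For (\ref{hls}), note that $|GF|\leq e(1-\Delta)^{-1}|F|$. None of these requires an upper bound on volumes.

\subsection{An estimate with an exceptional set}
For a closed set $E$, possibly empty, let $E_\rho=\{x:d(x,E)<\rho\}$.

\begin{lem}\label{exc}
There are positive constants $\delta$ and $C$, depending only on $n$ and $S$, with the following property. Assume the hypotheses of Theorem \ref{growth}. If $E$ is compact, $0<\rho\leq r\leq R$, and
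$$\int_{B(o,10r)\setminus E}\sigma^{n/2}d\mu\leq\delta,$$
then $\mu(B(o,r))\leq Cr^n\bigl(1+\rho^{-n}\mu(E_{2\rho})\bigr)$.
\end{lem}

\begin{proof}
By scaling, let $r=1$. Then (\ref{nc})--(\ref{hls}) hold, and (\ref{ric}) holds with $\kappa=-1$. We shall construct a time change whose curvature is bounded below away from $E$. We then divide $B(o,1)\setminus E_{2\rho}$ into pieces to which Lemma \ref{bishop} applies.

\smallskip
\emph{Step 1: a positive solution.} Consider the compact set
$$Z=\{x:d(x,o)\leq5,\ d(x,E)\geq\rho/2\}.$$
Take $\chi\in C_0^\infty(B(o,10)\setminus E)$ with $0\leq\chi\leq1$ and $\chi=1$ on $Z$. Put $K=2n+2$ and $W=K\chi\sigma$, so that $\|W\|_{n/2}\leq K\delta^{2/n}$.

By (\ref{gauss}), $\|P_t\|_{n/2\to s}\leq Ct^{-1+n/(2s)}$, and so $\|GW\|_s\leq C\delta^{2/n}$. By (\ref{hls}), $\|G(Wh)\|_s\leq C\delta^{2/n}\|h\|_s$. If $\delta$ is small, the Neumann series therefore gives a function $h\geq0$ with
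$$h=GF,\qquad F=W+Wh,\qquad\|h\|_s+\|Wh\|_p\leq C\delta^{2/n}.$$
It is smooth by (\ref{Geq}), and (\ref{gauss}) gives $P_1F\leq C\delta^{2/n}$.

Let $\gamma$ be a unit speed minimizing geodesic of length at most $1$. If $\gamma(\tau_0)$ is a point of $\gamma$ nearest to $y$, then $d(\gamma(\tau),y)\geq|\tau-\tau_0|/2$. So (\ref{gauss}) gives $\int_\gamma p_t(\cdot,y)\leq Ct^{-(n-1)/2}$. For $\Phi\geq0$ and $b\in\{p,n/2\}$, Jensen's inequality yields
$$\int_\gamma P_t\Phi\leq\Bigl(\int_\gamma P_t(\Phi^b)\Bigr)^{1/b}\leq Ct^{-(n-1)/(2b)}\|\Phi\|_b.$$
This is integrable over $0<t<1$, since $b>(n-1)/2$. Applying it to $W$ and to $Wh$, we get $\int_\gamma h\leq C\delta^{2/n}$.

Take $\delta$ so small that $\|h\|_s\leq1$, $P_1F\leq1$, $\int_\gamma h\leq1$ for all such $\gamma$, and $(\delta/v)^{2/n}\leq\eps_1$. Let $u=1+h$, and consider the time change by $K^{-1}\log u$. By (\ref{Geq}) and Lemma \ref{conf},
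\begin{equation}\label{onZ}
\Delta u\leq u\ \text{ on }M,\qquad\Ric_N\geq-2\tg\ \text{ on }Z.
\end{equation}
Moreover, $\td(o,x)<2$ for $x\in B(o,1)$. Hence a minimizing $\tg$-geodesic between two points of $B(o,1)$ has $\tg$-length less than $4$, and it lies in $B(o,5)$.

\smallskip
\emph{Step 2: the new distance near $E$.} Let
$$\Sigma=\{z\in B(o,5):d(z,E)=\rho\},\qquad\ell=\min(10^{-4},\sqrt{c_1})\,\rho.$$
For $z\in\Sigma$, put $m(z)=\inf_{B(z,\ell)}u^{1/K}$. We claim that there is $\eta=\eta(n)\in(0,1/10)$ such that
\begin{equation}\label{short}
\td(z,z')\leq\tfrac14\,\ell\,m(z)\quad\text{whenever }z\in\Sigma\text{ and }d(z,z')\leq\eta\ell.
\end{equation}

The ball $B(z,\rho)$ lies in $B(o,10)\setminus E$. By (\ref{nc}) and the choice of $\delta$, every ball of radius at most $\rho$ contained in it satisfies (\ref{FP}) with $\eps_1$. By Proposition \ref{reg}, $(y,t)$ is regular for all $y\in B(z,\rho/2)$ and $t\leq\ell$.

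By (\ref{onZ}), $e^tu$ is a positive supersolution of the heat equation, so $P_tu\leq e^tu$. Using (\ref{lower}) with $t=\ell^2$, we obtain
$$\fint_{B(z,\ell)}u\leq C\inf_{B(z,\ell)}u=C\,m(z)^K.$$
The function $\varphi=\td(z,\cdot)$ is locally Lipschitz, and $|\nabla\varphi|\leq u^{1/K}$. Let $y\in\{z,z'\}$ and $t\leq2\eta\ell$, and let $\varphi_{y,t}$ be the average of $\varphi$ over $B(y,t)$. By regularity and Jensen's inequality,
$$\fint_{B(y,t)}|\varphi-\varphi_{y,t}|\leq Ct\Bigl(\fint_{B(y,2t)}u\Bigr)^{1/K}\leq Ct\Bigl(\frac\ell t\Bigr)^{\nu/K}m(z)\leq C\sqrt{t\ell}\;m(z).$$
We sum this over the dyadic balls which shrink to $z$ and to $z'$, and use the inclusion $B(z',\eta\ell)\subset B(z,2\eta\ell)$. The result is $|\varphi(z)-\varphi(z')|\leq C\sqrt\eta\,\ell\,m(z)$, with $C=C(n)$. This proves (\ref{short}).

\smallskip
\emph{Step 3: the partition.} Let $z_1,\dots,z_J$ be a maximal $\eta\ell$-separated subset of $\Sigma$ for the distance $d$. The balls $B(z_j,\eta\ell/2)$ are disjoint and lie in $E_{2\rho}$. So (\ref{nc}) gives
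$$J\leq C\rho^{-n}\mu(E_{2\rho}).$$
Divide $Y=B(o,1)\setminus E_{2\rho}$ into Borel sets $Y_j$, by assigning a point $x$ to the first index $j$ which minimizes $\td(x,z_j)$. If $\Sigma$ is empty, use the single set $Y_1=Y$.

We claim that every minimizing $\tg$-geodesic between two points $x,y\in Y_j$ lies in $Z$. Otherwise it contains a point $w$ with $d(w,E)<\rho/2$. Between $x$ and $w$ it then meets $\Sigma$ at some point $z'$, and $d(z',z_i)\leq\eta\ell$ for some $i$. To get from $z'$ to $w$, it has to leave $B(z_i,\ell)$. Hence, by (\ref{short}),
$$\td(z',w)\geq\tfrac12\,\ell\,m(z_i)>\td(z',z_i).$$
It follows that $\td(x,z_j)\leq\td(x,z_i)<\td(x,w)$. In the same way, $\td(y,z_j)<\td(y,w)$. Adding these inequalities, we get $\td(x,y)<\td(x,w)+\td(w,y)$. This is impossible, since $w$ lies on a minimizing geodesic.

By (\ref{onZ}) and Lemma \ref{bishop}, for every $x\in Y_j$,
$$\mu(Y_j)\leq\tm(Y_j)\leq u(x)^{(n-2)/K}\,V_{-2}(4).$$
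If $\mu(Y_j)>1$, then the bound $\|h\|_s\leq1$ provides a point $x\in Y_j$ with $u(x)\leq2$. Thus $\mu(Y_j)\leq C$ in all cases, and
$$\mu(B(o,1))\leq C(1+J)+\mu(E_{2\rho}).$$
Since $\rho\leq1$, the lemma is proved.
\end{proof}

\subsection{Induction over the scales of concentration}

\begin{proof}[Proof of Theorem \ref{growth}]
Let
$$\Theta(t)=\sup\{r^{-n}\mu(B(x,r)):x\in M,\ 0<r\leq t\}.$$
We first observe that for $t\leq R$,
\begin{equation}\label{ext}
\Theta(t)\leq A\quad\text{implies}\quad\Theta(100t)\leq C(n,S,A).
\end{equation}
Indeed, take a maximal $t/4$-separated subset of $M$. By (\ref{nc}), applied after scaling, a ball of radius $3t/4$ contains at most $8^nA/v$ of its points. Following minimizing geodesics in steps of length $t/4$, we cover any ball of radius $100t$ by $C(n,S,A)$ balls of radius $t$. This gives (\ref{ext}).

Let $\delta$ be as in Lemma \ref{exc}, and put $E^0=\emptyset$. Given a compact set $E^k$, define
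$$r_{k+1}=\sup\Bigl\{r\leq R:\int_{B(x,r)\setminus E^k}\sigma^{n/2}d\mu\leq\delta\ \text{ for all }x\in M\Bigr\}.$$
This number is positive, since $\sigma^{n/2}$ is continuous and integrable. The supremum is attained, by monotone convergence. If $r_{k+1}=R$, we stop. Otherwise there is a closed ball of radius $2r_{k+1}$ whose part outside $E^k$ contributes more than $\delta$ to $\int\sigma^{n/2}d\mu$. We add this ball to $E^k$ to obtain $E^{k+1}$. The numbers $r_k$ are non-decreasing, and the process stops with $r_k=R$ for some $k\leq1+\Lambda/\delta$.

We show by induction that $\Theta(10r_k)\leq D_k$, where $D_k$ depends only on $n$, $S$ and $k$. Lemma \ref{exc} with $E=\emptyset$ bounds $\Theta(r_1/10)$, and (\ref{ext}) gives the case $k=1$.

Suppose that the bound holds for $k$, and that $r_k<R$. Put $E=E^k$ and $\rho=r_k$. The set $E_{2\rho}$ is contained in $k$ balls of radius $4r_k$, so
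$$\rho^{-n}\mu(E_{2\rho})\leq4^nkD_k.$$
For $r_k\leq r\leq r_{k+1}/10$, Lemma \ref{exc} gives $\mu(B(x,r))\leq C(1+4^nkD_k)r^n$. Smaller radii are covered by the induction hypothesis. Thus $\Theta(r_{k+1}/10)$ is bounded in terms of $n$, $S$ and $k$, and (\ref{ext}) completes the induction.

At the last step we obtain $\Theta(R)\leq C(n,S,\Lambda)$.
\end{proof}

\end{document}
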